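\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\newcommand{\tdis}{t_{\mathrm{dis}}}

\begin{document}
\title[A smooth time-periodic mixer]{A smooth time-periodic flow on the two-torus with stretched exponential mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a passive scalar on the two-dimensional torus, stirred by a time-periodic incompressible flow. Lipschitz flows of this kind can mix exponentially. For smooth ones no rate faster than polynomial was known, because smooth folding tends to create elliptic islands or neutral fixed points. We construct a $C^\infty$ time-periodic flow that mixes all $H^1$ data at a stretched exponential rate, uniformly in the initial time. With molecular diffusivity $\kappa$, its dissipation time is bounded by a power of $|\log\kappa|$.
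\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
In this paper we construct an infinitely smooth, time-periodic, incompressible flow on $\T^2$ that mixes faster than every power of time. We state the result first, and then discuss the method and earlier work.

Let $u$ be a divergence-free velocity field on $\T^2$, and consider
\begin{equation}\label{e:ad}
\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta .
\end{equation}
For $\kappa>0$ the \emph{dissipation time} $\tdis(u,\kappa)$ is the least $t$ such that $\|\theta_{s+t}\|_{L^2}\le\frac12\|\theta_s\|_{L^2}$ for all $s$ and all mean-zero data $\theta_s$.

\begin{theorem}\label{t:main}
There exist a divergence-free $u\in C^\infty(\R\times\T^2;\R^2)$, of period $1$ in time, and constants $c,C>0$ with the following properties.
\begin{enumerate}
\item \emph{(Stretched exponential mixing)} If $\kappa=0$, then for all $s,t\ge0$ and all mean-zero $\theta_s\in H^1$,
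\begin{equation}\label{e:mix}
\|\theta_{s+t}\|_{H^{-1}}\le C\exp\bigl(-ct^{1/49}\bigr)\|\theta_s\|_{H^1}.
\end{equation}
\item \emph{(Enhanced dissipation)} For $0<\kappa\le\frac12$ we have $\tdis(u,\kappa)\le C|\log\kappa|^{98}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem falls short of an exponential rate, and we do not know whether a smooth time-periodic exponential mixer on $\T^2$ exists. The exponents above are not optimized. The flow built here cannot mix faster than $e^{-C\sqrt t}$, since some balls of radius $r$ still have diameter $O(r)$ at a time of order $|\log r|^2$.
\end{remark}

\begin{remark}
Every periodic orbit of $u$ is hyperbolic. Indeed, a ball of radius $r$ about any other periodic point would follow it for $r^{-c}$ periods, contradicting~\eqref{e:mix}. In particular there are no elliptic islands of any size.
\end{remark}

The construction starts from a pseudo-Anosov homeomorphism isotopic to the identity. It is smooth except at four fixed points, where its invariant foliations are singular. Slowing it down there makes it smooth, but leaves neutral fixed points, which rule out fast mixing.

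We instead make the singularities \emph{wander}. In each period a close pair of singularities, which we call a dipole, arrives at each of the four points. One of its members replaces the resident singularity, and a new dipole leaves. The departing dipole must shrink forever, and doing this by local modifications would destroy smoothness.

We therefore hand the dipole to a device made of finitely many flat heteroclinic tangencies. There a box of size $\delta$ is stretched to macroscopic length, bent by a smooth map, and contracted again, in time $O(|\log\delta|)$. The same tangencies serve every scale. The main work is to show that they do not destroy hyperbolicity for the rest of the fluid.

\subsection{Literature review}
Elgindi and Zlato\v s~\cite{EZ} constructed time-periodic exponential mixers of Sobolev regularity. Lipschitz ones were found in~\cite{MSW,ELM}. Spatially smooth exponential mixers on $\T^2$ are known from random constructions~\cite{BBP,BCG}, which are not periodic; see the survey~\cite{CCIM}. Cooperman, Iyer, Rowan and Son~\cite{CIRS} observed that the mixing constants of these random flows deteriorate with the initial time. They asked for a flow more regular than Lipschitz whose exponential mixing is uniform in the initial time. In three dimensions Jiang and Zhang~\cite{JZ} have since built a smooth steady exponential mixer. Their flow has stagnation points, so it does not give a periodic planar flow.

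In the smooth periodic planar case one must avoid elliptic islands, which are abundant in the natural examples~\cite{Du}. Katok~\cite{Ka} and Gerber--Katok~\cite{GK} obtained smooth Bernoulli maps of surfaces by slowing down singular hyperbolic maps. Polynomial rates for maps of this type were proved in~\cite{PSS,Ve}. To our knowledge, Theorem~\ref{t:main} gives the first superpolynomial rate for a smooth area-preserving diffeomorphism of $\T^2$ isotopic to the identity. For the passage from mixing to dissipation see~\cite{FI,CDE,CIRS}.

Several ingredients are borrowed. The slow-down is Katok's idea, and the cone argument is Wojtkowski's~\cite{Wo}. Non-smooth maps with infinite orbits of singularities appear in~\cite{CH,CG}. Enrich~\cite{En} inserted a degenerate heteroclinic tangency into an Anosov map. That products of H\'enon-like maps, and hence returns near flat tangencies, approximate arbitrary dynamics is due to Turaev and coauthors~\cite{Tu,GTS,BT}. Our mixing proof uses a growth lemma in the style of~\cite{Ch}, bounded curves as in~\cite{Bu}, the crossing of forward and backward curves as in~\cite{ELM}, and an operator renewal equation as in~\cite{Sa}.

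\subsection*{Plan of this paper}
In Section~\ref{s:main} we construct the period map $f$ and prove Theorem~\ref{t:main}, assuming two lemmas. Section~\ref{s:hyp} shows that $f$ is hyperbolic, and Section~\ref{s:growth} shows that short unstable curves grow. The two lemmas are proved in Section~\ref{s:lemmas}.

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

\subsection{The background map}\label{s:background}
A \emph{flat surface} is glued from pieces of the plane by maps $z\mapsto\pm z+c$, and has isolated conical \emph{vertices}. Horizontal and vertical leaves, and the \emph{slope} $|dy/dx|$ of a vector, are well defined. A leaf ending at a vertex is a \emph{prong}. Area-preserving polar coordinates at the vertices define the smooth structure. Let $\mathcal C$ be the field of cones of slope at most $1$, let $g_\lambda(x,y)=(\lambda x,y/\lambda)$, and let $X_k$ be the infinite flat cone of angle $k\pi$.

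Consider the mapping classes of the five-punctured sphere that become trivial when any one puncture is forgotten. By~\cite{Wh} they form a nontrivial group, all of whose nontrivial elements are pseudo-Anosov. Take one. By the Euler--Poincar\'e formula it has four or five vertices of angle $\pi$. If it had four, it would remain pseudo-Anosov after forgetting the fifth puncture. So it has five, and one vertex of angle $3\pi$.

Let $X$ be the double cover branched over four of the punctures, with deck involution $\iota$. It is a torus with two vertices of angle $\pi$ and two of angle $3\pi$. A power of our map lifts to a homeomorphism $F_0$ of $X$, isotopic to the identity, with derivative $\pm g_{\lambda_0}$ for some $\lambda_0>1$. We may assume that $F_0$ fixes all prongs and branch points, with positive eigenvalues at the latter. We use the standard facts~\cite{FLP} that no leaf joins two vertices, and that both foliations are minimal on the orientation double cover, which is connected.

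Let $q$ be a branch point. Choose a point $p\ne\iota p$ of even period $2m$, with positive eigenvalues, such that $F_0^mp\notin\{p,\iota p\}$. Such points are obtained by closing up an orientation-preserving homoclinic orbit of $q$ after a long stay near $q$. Put $F=F_0^{2mk}$, with $k$ odd and large, so that $DF=\pm g_\lambda$ with $\lambda$ large.

We use flat coordinates $(x,h)$ centred at $p$ and $(s,y)$ centred at $q$, continued along the leaves through these points. A \emph{crossing} is a point of $W^u(q)\cap W^s(p)$. It has coordinates $(s,y)=(\nu,0)$ and $(x,h)=(0,\mu)$. Only finitely many orbits of crossings have $|\mu\nu|$ below a given bound. Let $o$ minimize $|\mu\nu|$. Choose units and orientations so that $\mu=\nu=1$ at $o$, and so that the two coordinate systems differ there by a translation. Then
\begin{equation}\label{e:cross}
|\mu\nu|\ge1\text{ for all crossings},\qquad \nu^2\in\lambda^\Z\text{ only on the orbit of }o.
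\end{equation}
For the second claim, note that the points $\nu=-1,\pm\sqrt\lambda$ are the images of $o$ under $\iota$, $F_0^{mk}$ and $\iota F_0^{mk}$. They lie on the stable leaves of fixed points of $F$ other than $p$.

\subsection{Dipoles}\label{s:dipoles}
We need two standard cut-offs.
\begin{itemize}
\item[(C1)] Suppose an area-preserving diffeomorphism of $X_k$ equals $g_\lambda+O(1)$ at infinity, with derivative $g_\lambda+O(1/|z|)$. It can be changed outside any large disk so as to equal $g_\lambda$ near infinity, with derivative there arbitrarily close to $g_\lambda$.
\item[(C2)] Given a path from $A_0$ to $A_1$ in $SL_2(\R)$, some area-preserving diffeomorphism of $\R^2$ equals $A_0$ on a given disk about $0$, equals $A_1$ near infinity, and has derivative arbitrarily close to the path.
\end{itemize}
For (C1), cut off a generating function on a large annulus; it is single-valued because enclosed areas are preserved. For (C2), cut off finitely many linear maps close to the identity at widely separated scales.

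\subsubsection*{Slow-down}
Let $a$ be even, supported in a very small interval, equal to $t^2$ near $0$, and satisfy $a''\le2$. Let $b$ be an even cut-off, $0\le b\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. With $\xi=x+y$ and $\eta=x-y$, put
\[
4E=\xi^2-\eta^2-a(\xi)b(\eta)+a(\eta)b(\xi).
\]
Then $E_{\xi\xi}\ge0\ge E_{\eta\eta}$. Along the Hamiltonian flow of $E$,
\[
\tfrac{d}{dt}(d\xi\,d\eta)=2E_{\xi\xi}\,d\xi^2-2E_{\eta\eta}\,d\eta^2\ge0,
\]
so the flow preserves $\mathcal C=\{d\xi\,d\eta\ge0\}$. Also $E=0$ on a square $S$, and $E=xy$ outside $C_*S$ for some constant $C_*$. Since $E$ is even, it is defined on each $X_k$.

On any flat surface, let $\hat g_\lambda$ be $g_\lambda$, replaced near each vertex by the time $\log\lambda$ flow of a small rescaled copy of $E$. It is a smooth area-preserving map onto the deformed surface. It preserves $\mathcal C$ and is an isometry near the vertices.

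\subsubsection*{The dipole}
Let $D_\ell$ consist of the half-planes $\{x\ge0\}$ and $\{x\le0\}$, glued as follows. On the right one, identify $(0,y)$ with $(0,-y)$ for $|y|\le\ell$. For $y\ge0$, glue $(0,\pm(\ell+y))$ on the right to $(0,\pm y)$ on the left. This surface has vertices of angles $\pi$ and $3\pi$, joined by a vertical segment of length $\ell$, and $g_\lambda D_\ell=D_{\ell/\lambda}$.

Define $\chi\colon D_1\to\R^2$ outside a compact set as follows. On the left it is the identity. On the right it is the time one map of the Hamiltonian $\operatorname{sgn}(y)\,x\,b(4x/|y|)$, which near the boundary is translation by $(0,\mp1)$. Thus $\chi$ is smooth across the gluing, $D\chi=I+O(1/|z|)$, and $\chi$ is the identity outside the sectors $0\le x\le|y|$. The Hamiltonian vanishes on the boundary, so $\chi$ preserves the area enclosed by large curves.

By Moser's theorem~\cite{Mo}, $\chi$ extends to an area-preserving diffeomorphism of $D_1$ onto $\R^2$. We take it to be a translate of the polar chart near each vertex, and call the images $z_1,z_2$ of the vertices \emph{singular points}. Put $\chi_\ell(z)=\ell\chi(z/\ell)$.

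Let $Z$ be a disk outside which $D\chi$ is within $1/100$ of $I$. Let $\mathcal K=\chi_*\mathcal C$ on $Z$, and $\mathcal K=\mathcal C$ elsewhere. An \emph{outgoing dipole of size $\ell$} is a copy of $\mathcal K$ scaled by $\pm\ell$, and its \emph{zone} is the copy of $Z$. An \emph{incoming} dipole is the same with horizontal and vertical interchanged. By the \emph{mirror image} of a map we mean its inverse with horizontal and vertical interchanged.

\subsubsection*{Transit}
Fix a large $\lambda_*\ge10C_*$. For $\tau\in[\lambda_*,\lambda_*^2]$, take $\chi_{1/\tau}\hat g_\tau\chi_1^{-1}$ and apply (C1), so that it equals $g_\tau$ outside a fixed square $[-R,R]^2$. Composing rescaled copies of these \emph{elementary} maps gives a \emph{transit map} $\mathsf T$ from the outgoing dipole of size $1$ to that of size $1/\lambda$. It equals $g_\lambda$ outside the same square $[-R,R]^2$. Its mirror image enlarges an incoming dipole by $\lambda$.

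\subsubsection*{Exchange}
For $k=1$, let $\Sigma^+(\ell,d)$ be $D_\ell$ with $\{x<-d\}$ removed and the line $x=-d$ folded about $y=0$. For $k=3$, let it be $D_\ell$ with a half-plane inserted along the ray $\{x\ge d,\ y=0\}$. The same surgery turns $\R^2$ into $X_k$. So for $d\gg\ell$ the map $\chi_\ell$ induces a diffeomorphism $\chi^+\colon\Sigma^+\to X_k$, which places an outgoing dipole on a horizontal prong at distance $d$. Define $\Sigma^-$ and $\chi^-$ by interchanging horizontal and vertical. Then
\begin{equation}\label{e:swap}
\Sigma^-(\ell,d)=\Sigma^+(d,\ell).
\end{equation}
Indeed, for $k=1$ the surface consists of two quadrants, a horizontal half-strip and a vertical half-strip, with the short sides of the strips folded. For $k=3$ it is $X_1$ with a half-plane inserted along the tail of each prong. Both descriptions are symmetric. In~\eqref{e:swap} the isolated vertex of each side belongs to the dipole of the other.

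Fix $d\gg R$ and let $\tau\in[\frac12,2]$. By~\eqref{e:swap}, $g_d$ maps $\Sigma^-(1,\tau d)$ onto $\Sigma^+(\tau,d)$. For a suitable choice of the outgoing prong, (C1) applies to $\chi^+\hat g_d(\chi^-)^{-1}$. Precede and follow the resulting map by transit maps of factor $\sqrt{\lambda/d}$, slowed down at the vertex of $X_k$.

After scaling we obtain an \emph{exchange map} of $X_k$ for any $d_\pm$ with ratio in $[\frac12,2]$. It takes an incoming dipole of size $d_+/\lambda$ at distance $d_-$ to an outgoing dipole of size $d_-/\lambda$ at distance $d_+$. It is a smooth diffeomorphism, and equals $g_\lambda$ outside
\begin{equation}\label{e:exbox}
\{|x|\le Cd_+/\lambda,\ |y|\le Cd_-\},\qquad C\text{ independent of }\lambda .
\end{equation}

The transit and exchange maps have the following properties.
\begin{itemize}
\item[(K1)] They map cones into cones. Away from the zones and the slow-down regions, the image cones have slope less than $\frac12$.
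\item[(K2)] Call an elementary step \emph{weak} if it starts in one of the squares $2C_*S$. All other steps map the closed cone uniformly into the open cone. A run of weak steps follows a single singular point, and all but boundedly many of its steps start in $\frac12S$, where the map is an isometry.
\end{itemize}
For (K1), in the flat coordinates each elementary map is $\hat g$, and wherever we switch between $\mathcal C$ and $\chi_*\mathcal C$ it is $g$. For (K2), the slow-down fixes $S$, and the squares of successive transit steps differ in size by a factor at least $10C_*$. A composite step is called weak, or isometric, if all its elementary steps are.

\subsection{A product of H\'enon-like maps}\label{s:henon}
We now imitate the rescaled transit map $\lambda\mathsf T$ by a product of maps
\[
M_i(\xi,\eta)=(V_i(\xi)+\eta,\,-\xi),\qquad V_i(\xi)=v_i\xi+k_i(\xi),\qquad k_i\in C_c^\infty(\R).
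\]
The derivative of $M_i$ sends $(r,-1)$ to $r\,(V_i'-1/r,\,-1)$. Let $r_0=r_1=r_N=\lambda$, and let $r_2,\dots,r_{N-1}$ consist of copies of
\[
4,\ 1,\ \tfrac12,\ \tfrac12,\ -4,\ -1,\ -\tfrac12,\ -\tfrac12 .
\]
Put $v_i=r_i+1/r_{i-1}$. Then $|v_i|\ge\frac54$, and $v_i$ has the sign of $r_i$.

In each copy after the first, the $v_i$ are $2,\frac54,\frac32,\frac52$ followed by their negatives. The product of these eight linear maps fixes $(1,0)$ and $(1,2)$, so it is the identity. Hence the product $\Pi$ of all $N$ linear maps does not depend on the number of copies. It has eigenvalues $\lambda^{\pm2}$, and maps slopes at most $2$ to slopes below $\frac14$.

Join $g_\lambda$ to $\Pi$ through matrices with this last property. By (C2) we obtain a map $\Psi_0$ that equals $\lambda\mathsf T$ on a large disk, equals $\lambda\Pi$ near infinity, and satisfies (K1) and (K2) for $\mathcal K$. Near $z_j$ it is dilation by $\lambda$ about $z_j$.

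\begin{lemma}\label{l:henon}
There is a compact set $Q$ such that, for each $\epsilon>0$, one can choose $N$ and $k_i$ with $|V_i'|\ge1.24$ and the following properties.
\begin{enumerate}
\item[(a)] The map $\Psi=\lambda M_N\cdots M_1$ is $\epsilon$-close to $\Psi_0$ in $C^2$, equals $\lambda\Pi$ outside $Q$, and has the same $1$-jet as $\Psi_0$ at $z_1$ and $z_2$.
\item[(b)] Start outside $Q$ with a vector of slope at most $2$, and apply $M_1,\dots,M_i$. The result has slope less than $3$, and less than $\frac14$ if $i=N$. This stays true if $V_{i-1}'$ and $V_i'$ are replaced by numbers of the same sign and larger modulus.
\end{enumerate}
\end{lemma}

\begin{proof}
Choosing $k_i$ at the last index of a copy inserts a horizontal shear after that copy. Choosing it at the first index inserts a vertical shear before the copy. Write $\Pi=\Pi_2\Pi_1$, splitting after the first copy. We must approximate $\Phi=\Pi_2^{-1}\lambda^{-1}\Psi_0\Pi_1^{-1}$ by a product of small shears. This map is area-preserving and compactly supported, hence Hamiltonian.

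Take Hamiltonians $A(\xi)$ and $B(\eta)$ with $A',B'\in C_c^\infty$. The commutator of their flows for small times $\tau,\tau'$ is compactly supported. To leading order it is the time $\pm\tau\tau'$ flow of $A'(\xi)B'(\eta)$. Such products span a dense subspace of the smooth functions supported in an open square. By Trotter's formula, $\Phi$ is a $C^2$ limit of products of commutators of arbitrarily small shears, with all the commutators supported in one square.

To match the jets, take finitely many commutators whose $\tau'$-derivatives span all variations of area-preserving $1$-jets at the two points, and use the inverse function theorem. This proves (a).

Outside the square every commutator is the identity, so the errors from the $k_i$ do not accumulate. After $M_1$ the vector has direction $(r,-1)$ with $1/r=1/\lambda+O(\lambda^{-2})$. All later values of $r$ are therefore close to $r_2,r_3,\dots$. Increasing $|V_{i-1}'|$ increases $|r|$ at index $i-1$ without changing its sign. This moves the next value from $r_i$ towards $v_i$, which has the same sign. Increasing $|V_i'|$ then only increases its modulus. This proves (b).
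\end{proof}

The value of $\epsilon$ is fixed in Lemma~\ref{l:box}. Since $\Psi-\lambda\Pi$ is bounded and $\lambda\Pi$ is hyperbolic, there is a large square $P\supset Q\cup Z\cup\Psi^{-1}Z$ with the following property. A $1$-pseudo-orbit of $\Psi$ that stays in a given bounded set lies in $P$, except for boundedly many terms at its two ends.

Choose $R_N,\dots,R_1$, in this order, so large that each $k_i$ is supported in $|\xi|\le R_i-2$, that orbits from $3P$ satisfy $|\xi|\le R_i-2$ when $M_i$ is applied, and that
\begin{equation}\label{e:nested}
R_{i-1}\ge\max_{|\xi|\le R_i+1}|V_i(\xi)|+R_{i+1}+3\qquad(2\le i<N).
\end{equation}

\subsection{Construction of the period map}\label{s:links}
The remaining choices are made in this order: a large integer $n_0$, the link points, a small $w$, the entry and exit points, a small $\ell_0$, a small $\delta_0\in\lambda^\Z$, and finally a small $\rho$. Until Lemma~\ref{l:growth}, the constants $c,C$ depend only on Sections~\ref{s:background}--\ref{s:henon}. Constants $C'$ may depend on everything chosen before $\delta_0$. We write $o(1)$ for quantities made small by the choice of $\delta_0$ and then $\rho$.

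Each vertex of $X$ receives an \emph{outgoing device} and an \emph{incoming device}. We describe the former. The latter is its mirror image, with $p$ and $q$ interchanged. Where the sign of the dipole requires it, we conjugate $\Psi$ by $-I$.

\subsubsection*{Link points}
A device has $N$ \emph{links}. Link $i$ is built at a point $(x_i,0)\in W^u(p)$ whose image under some power of $F$ is a point $(0,y_i)\in W^s(q)$, with derivative $\sigma_ig_{\Lambda_i}$ and $\sigma_i=\operatorname{sgn}v_i$. By minimality, the possible pairs $(x_i,y_i)$ are dense in $[1,2]^2$. Put
\[
\alpha_i=y_{i-1},\quad\beta_i=x_{i+1},\qquad\text{except that}\qquad\alpha_1=\lambda y_N,\quad\beta_N=x_1/\lambda .
\]

Call a crossing \emph{short} if $|\mu\nu|\le\lambda^{2n_0+2}$. Let $\mathcal A$ be the set of numbers $\pm\lambda^j\mu^{-2}$ and $\pm\lambda^j\nu^{-2}$, over short crossings and $j\in\Z$. For links $i,k,l$ of any of the eight devices, and $A,B\in\mathcal A$, consider
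\begin{equation}\label{e:forms}
\frac{Ax_k-By_l-(\beta_i-\alpha_i)}{\max(|A|,|B|,1)}
\end{equation}
as a linear form in all the link coordinates. The nonzero forms have a countable compact closure that does not contain $0$. So on an open dense set of coordinates their values are bounded away from zero. We choose distinct link points in this set.

\subsubsection*{Entry points}
Take $w$ so small that no $|\mu|$ or $|\nu|$ of a short crossing lies in $[1-4w,1+4w]\setminus\{1\}$. Choose an \emph{entry point} $(0,\mu_e)\in W^s(p)$ on the outgoing prong of the vertex, with $1<\mu_e<1+w^3$. Choose the \emph{exit point} of the incoming device in the same way, on $W^u(q)$ and the incoming prong. By minimality, we can make their distances from the vertex, along the prongs, nearly equal.

\subsubsection*{Links}
Define $H_i$ near $0$ by
\[
H_i(\delta+\beta_i\delta^2)=\delta+\alpha_i\delta^2 .
\]
For $i=1$ add a bump, constant for $|s/\delta_0-1|\le w$ and supported in $|s/\delta_0-1|\le2w$, so that $H_1(\delta_0+\beta_1\delta_0^2)=\delta_0\mu_e$. Let $\omega$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$, to $e^{-1/\tau}$ on $(0,\frac14]$, and to $1$ on $[1,\infty)$. Define $B_i$ and $\Omega_i$ by
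\[
B_i'=V_i,\qquad\Omega_i''(\xi)=\omega(|\xi|-R_i),\qquad B_i(0)=\Omega_i(0)=\Omega_i'(0)=0 .
\]

At link $i$ we measure $x$ and $y$ from $x_i$ and $y_i$. We change $F$ in a disk of radius $C'\delta_0$ about the link point, in two steps.

First use (C2), along a path with constant upper left entry, to make the transition $(x,h)\mapsto(s,y)$ equal to $(\sigma_i\Lambda_ix+h,-x)$ where $|x|,|s|\le2\delta_0$. We keep $|\partial_xs|\ge\Lambda_i/2$ throughout. This linear map is generated by $G_0=xs-\sigma_i\Lambda_ix^2/2$ through the relations
\begin{equation}\label{e:gen}
h=G_x(x,s),\qquad y=-G_s(x,s).
\end{equation}

Next replace $G_0$ by $G=G_0+\zeta(x/\delta_0)\zeta(s/\delta_0)(G_1-G_0)$, where
\[
G_1=xH_i(s)-s^2\rho^2B_i(x/\rho)-\sigma_i\Lambda_i\rho^2\Omega_i(x/\rho).
\]
The cut-off $\zeta$ equals $1$ on $[-1-2w,1+2w]$ and vanishes outside $[-1-3w,1+3w]$. Since $G_{xs}=1+O(w)$, the relations~\eqref{e:gen} define a smooth area-preserving diffeomorphism.

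\subsubsection*{Stages}
A \emph{level} is a number $\delta\in\lambda^\Z$ with $\delta\le\delta_0$. Take the point near $o$ with $p$-coordinates
\begin{equation}\label{e:chart}
(\delta x_i,\ 1+\delta\alpha_i)+\rho\delta\,(\xi,\eta).
\end{equation}
For $i=1$ and $\delta=\delta_0$, replace $1+\delta\alpha_1$ by $\mu_e$. After $\log_\lambda(1/\delta)$ linear steps this point reaches link $i$, with $x=\rho\xi$. After the link, and as many steps again, it is back near $o$, at the point $(\delta\beta_i,1+\delta y_i)+\rho\delta(\xi',\eta')$. As long as these coordinates are bounded, \eqref{e:gen} gives
\begin{equation}\label{e:return}
(\xi',\eta')=M_i(\xi,\eta)+\bigl(\sigma_i\Lambda_i\delta^{-2}\Omega_i'(\xi),\,0\bigr)+O(\delta).
\end{equation}
For $|\xi|\le R_i$ the middle term vanishes and the error is $O(\delta)$ in $C^2$.

The point is now in position for link $i+1$ at level $\delta$ or, if $i=N$, for link $1$ at level $\delta/\lambda$. We call these transitions \emph{designed}. A trip through links $1,\dots,N$ at one level is a \emph{stage}. In the charts~\eqref{e:chart} with $i=1$, a stage acts on $3P$ as $\Psi+O(\delta)$.

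The points $z_j$ are repelling for $\Psi$, so each is shadowed within $O(\delta)$ by a true forward orbit. We adjust the charts inside $Z$ by area-preserving maps, $O(\delta)$-close to the identity, so that these orbits sit exactly at $z_1$ and $z_2$.

\subsubsection*{The map $f$}
Let $L_+$ be the distance along the prong from the vertex to the centre $(\delta_0x_1,\mu_e)$ of the first chart. Define $L_-$ in the same way for the incoming device. Take $n$ large, and replace $F$ near the vertex by the exchange map with $d_\pm=\lambda^{-n}L_\pm$.

Along the outgoing prong insert $n$ rescaled transit maps. They carry the dipole to the centre of the first chart, where its size is $L_-\lambda^{-2n-1}$. Define $\rho$ for this device by setting this size equal to $\rho\delta_0$, and let the last transit map land in the adjusted chart. Do the same, in mirror image, on the incoming side. The eight values of $\rho$ tend to $0$ as $n\to\infty$, and we denote them all by $\rho$.

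Let $f$ be the resulting map. By~\eqref{e:exbox}, for large $\lambda$ and small $\delta_0,\rho$, we have changed $F$ in finitely many disjoint disks. These contain the vertices and have diameter $o(1)$. So $f$ is a $C^\infty$ area-preserving diffeomorphism, isotopic to the identity and $o(1)$-close to $F$ in $C^0$.

\subsection{Proof of Theorem~\ref{t:main}}
By Moser's theorem we may identify $X$, with normalized area, with the standard $\T^2$. Let $U\phi=\phi\circ f^{-1}$. Let $J$ be convolution with a standard even mollifier of radius $\varepsilon$, and let $j_z$ be its kernel centred at $z$. The first lemma says that any two blobs overlap after a polylogarithmic time.

\begin{lemma}\label{l:minor}
Let $\varepsilon$ be small, and let $T$ be an integer with $C|\log\varepsilon|^4\le T\le|\log\varepsilon|^5$. For all $z,z'$ there is $n=n(z,z')\in[T,5T)$ such that
\[
\langle U^nj_z,j_{z'}\rangle\ge cT^{-2}\quad\text{and}\quad\langle U^{n+1}j_z,j_{z'}\rangle\ge cT^{-2}.
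\]
\end{lemma}

The second says that an occasional mollification barely changes correlations.

\begin{lemma}\label{l:stable}
There is $A$ such that the following holds for large $L$ and $\varepsilon=e^{-AL^2}$. Let $|\phi|,|\psi|\le1$ have Lipschitz constants at most $\varepsilon^{-2}$, and let $L^5\le m,n\le L^{50}$. Then
\[
|\langle(J^2-1)U^m\phi,U^{-n}\psi\rangle|\le e^{-cL}.
\]
\end{lemma}

We postpone their proofs and deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{t:main}]
\emph{Step 1.} Given a large $n$, let $L=n^{1/49}$, $\varepsilon=e^{-AL^2}$ and $T=\lceil CL^8\rceil$. On mean-zero $L^2$ functions define
\[
P_t=JU^tJ,\qquad\mathcal Q(\zeta)=\frac1{4T+1}\sum_{t=T}^{5T}\zeta^tP_t .
\]
The kernels of the $P_t$ are doubly stochastic. So for $|\zeta|=1$, Lemma~\ref{l:minor} gives
\begin{align*}
\operatorname{Re}\langle(1-\mathcal Q(\zeta))\phi,\phi\rangle
&=\frac1{2(4T+1)}\sum_t\iint P_t(z',z)\,|\phi(z')-\zeta^t\phi(z)|^2\\
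&\ge cT^{-3}\sum_{i=0,1}\iint|\phi(z')-\zeta^{n(z,z')+i}\phi(z)|^2 .
\end{align*}
The last sum controls $|\zeta-1|^2\|\phi\|^2$. Since $|\zeta^t-1|\le5T|\zeta-1|$, it also controls $T^{-2}\iint|\phi(z')-\phi(z)|^2=2T^{-2}\|\phi\|^2$. The left side is therefore at least $cT^{-5}\|\phi\|^2$.

By the minimum principle and the bound $\|\mathcal Q'\|\le CT$, the same estimate holds for $|\zeta|\le1+cT^{-6}$. Thus $(1-\mathcal Q(\zeta))^{-1}=\sum\mathcal R_m\zeta^m$ with
\[
\|\mathcal R_n\|\le CT^5e^{-cn/T^6}\le e^{-cL}.
\]

\emph{Step 2.} The operator $\mathcal R_n$ is a positive combination of products $P_{t_k}\cdots P_{t_1}$ with $\sum t_i=n$. Let $a_n$ be its total weight. Counting products with one or two factors gives $a_m\ge c/T$ for $T\le m\le6T$. Later $a_m$ are averages of earlier ones, so $a_n\ge c/T$.

Let $\phi$ and $\psi$ have mean zero and Lipschitz norm at most $1$. In $\langle P_{t_k}\cdots P_{t_1}\phi,\psi\rangle$, removing the two outer factors $J$ costs $C\varepsilon$. Remove the inner factors $J^2$ one at a time, beginning with the last in time. By Lemma~\ref{l:stable} each costs $e^{-cL}$. Hence
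\[
|\langle U^n\phi,\psi\rangle|\le a_n^{-1}\|\mathcal R_n\|+Cne^{-cL}\le C\exp(-cn^{1/49}).
\]

\emph{Step 3.} By Moser's theorem again, $f$ is joined to the identity by a smooth path of area-preserving diffeomorphisms. Taking the path constant near its ends, we see that $f$ is the period map of a smooth, $1$-periodic, divergence-free $u$.

Mollifying an $H^1$ function of norm $1$ at scale $r$ changes it by $Cr$ in $L^2$ and gives Lipschitz norm $C/r$. So Step~2 implies~\eqref{e:mix} at integer times, with a smaller $c$. Flow maps over times at most $1$ are uniformly bounded on $H^{\pm1}$, which gives~\eqref{e:mix} for all $s,t$.

Finally, let $u$ be Lipschitz and mix at a decreasing rate $h(t)$, uniformly in the initial time. Let $\tau\ge2$ be the first time with $\tau^{-2}h(\tau/3)\le2^8(\|\nabla u\|_\infty+1)\kappa$. By~\cite[Section 1.3]{CIRS}, mean-zero solutions of~\eqref{e:ad} lose at least a fraction $c/\tau$ of their energy in time $\tau$. Here $\tau\le C|\log\kappa|^{49}$, and iteration gives $\tdis\le C\tau^2$.
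\end{proof}

\section{Hyperbolicity of $f$}\label{s:hyp}

\subsection{Passages through a link}
A \emph{passage} is a transition $(x,h)\mapsto(s,y)$ through a link disk. Its \emph{depth} is $\delta=\max(|h|,|s|)$. We ignore the null set where $\delta=0$. Its \emph{core} consists of the transition and the $\lfloor\log_\lambda(1/\delta)\rfloor$ linear steps on each side. By~\eqref{e:cross}, different cores can share only an endpoint.

At the two ends of a core we use the components $(\delta\,dx,dh/\delta)$ and $(ds/\delta,\delta\,dy)$. They differ from the flat ones by factors at most $\lambda$. In these components the upper left entry of the derivative is $V=\delta^{-2}\partial_xs$.

In the \emph{strip} $\{|x|\le(R_i+1)\rho,\ |s|\le2\delta_0\}$, with $\zeta=\zeta(s/\delta_0)$ and $\xi=x/\rho$, we have
\begin{gather}
\vartheta:=|G_{xx}|=(1-\zeta)\Lambda_i+\zeta s^2|V_i'(\xi)|+\zeta\Lambda_i\,\omega(|\xi|-R_i),\label{e:angle}\\
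|h-s|\le O(w)|s|+C\rho\vartheta .\label{e:hs}
\end{gather}
The derivative there is
\begin{equation}\label{e:matrix}
\begin{pmatrix}V&1+O(w)\\-1+O(w)&o(1)\end{pmatrix},\qquad|V|=(1+O(w))\,\vartheta/\delta^2 .
\end{equation}
In the rest of the disk $|V|\ge1/(C'\delta_0^2)$, and the other entries are at most $C'$.

Call a passage \emph{steep} if $|V|\ge\lambda^{n_0}$, and \emph{mild} otherwise. By~\eqref{e:angle} and~\eqref{e:hs}, a mild passage lies in the strip and satisfies
\begin{equation}\label{e:mild}
|V|\ge1.2,\qquad h/s=1+O(w),\qquad|\xi|\le R_i+o(1),\qquad\Lambda_i\delta^{-2}\Omega_i'(\xi)=o(1).
\end{equation}
The last bound follows from $|\Omega_i'|\le(|\xi|-R_i)_+\,\Omega_i''$.

A \emph{box} is one of the following: the square of a transit map, a set~\eqref{e:exbox}, or the square $P$ at the start of a stage. On the incoming side we take the domains of the mirror maps. A \emph{box step} is the corresponding transit, exchange or stage, applied on the tripled box. On a box of size $b$ its first two derivatives are bounded by $C$ and $C/b$. Along a string of consecutive box steps, sizes increase geometrically up to the exchange box, which may be repeated, and then decrease geometrically.

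We also regard a visit to a tripled transit or exchange box as a core of length one. The steps between cores are linear and form \emph{gaps}. A \emph{separator} is a steep passage or $n_0$ consecutive steps of a gap. A \emph{cluster} is a maximal sequence of cores not interrupted by a separator.

\subsection{Runs of mild passages}

\begin{lemma}\label{l:runs}
If three consecutive cores of a cluster are passages, then both transitions between them are designed. In an outgoing device, a maximal run of mild passages joined by designed transitions has the following properties, provided it has at least two passages.
\begin{enumerate}
\item It begins at link $1$ or link $N$.
\item In each complete or incomplete stage, all passages but the last two have $|\xi|\le R_i-1$.
\item All but $C$ of its stages start in $P$.
\end{enumerate}
The mirror statements hold for incoming devices.
\end{lemma}

\begin{proof}
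Between two successive passages of a cluster, the orbit is $o(1)$-close to bounded arcs of both $W^u(q)$ and $W^s(p)$. So it follows a short crossing. Let the three links be $l,i,k$. Linearity of $F$ gives, at the middle passage,
\[
h=\delta_1\bigl(\mu\pm\delta_2(y_l+o(1))\bigr),\qquad s=\delta_3\bigl(\nu\pm\delta_4(x_k+o(1))\bigr).
\]
Here $\mu$ belongs to the first crossing, $\nu$ to the second, and the $\delta_j=o(1)$ are powers of $\lambda$.

The possible values of $\delta_1\mu/\delta_3\nu$ are discrete. So for small $w$, \eqref{e:mild} forces $\delta_1\mu=\delta_3\nu$, and hence $h/s=1+o(1)$. By the choice of $w$, either $|s|/\delta_0<1-3w$ or $|s|/\delta_0=1+o(1)$. The case $i=1$, $s\approx\delta_0$ is impossible, since it gives $h/s\approx\mu_e$. Thus the cut-off and the bump play no role, and
\[
s-h=(\beta_i-\alpha_i+o(1))s^2 .
\]

Comparing the last two displays shows that~\eqref{e:forms} is $o(1)$ for $A=\pm\delta_4/(\delta_3\nu^2)$ and $B=\pm\delta_2/(\delta_1\mu^2)$. This form must therefore vanish identically. So $l$ and $k$ are the designed neighbours of $i$, and $\nu^2\in\lambda^\Z$. By~\eqref{e:cross} and $\delta_1\mu=\delta_3\nu$, both crossings lie on the orbit of $o$. The values of $A$ and $B$ then give the designed levels.

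Now suppose a run contains links $i$ and $i+1$ of one stage, with $i\ge2$. By~\eqref{e:return}, \eqref{e:mild} and~\eqref{e:nested}, the point reaches link $i$ with $|\eta|\le R_{i-1}-2$. Its backward orbit therefore goes through link $i-1$, with $|\xi|\le R_{i-1}-1$, and that passage is mild. Induction gives (1) and (2). The starting points of the complete stages form a bounded $o(1)$-pseudo-orbit of $\Psi$, which gives (3).
\end{proof}

The orbits of the link points, entry points and exit points are disjoint, and the prongs are distinct from the leaves through $p$ and $q$. So for small $\delta_0$ and $\rho$ every cluster has one of three types.
\begin{itemize}
\item[(A)] One or two passages.
\item[(B)] A run as in Lemma~\ref{l:runs}.
\item[(C)] Visits to the transit and exchange boxes of one vertex. These may be followed by (A) or (B), starting at link $1$ of its outgoing device at level $\delta_0$. They may be preceded by the mirror image of this.
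\end{itemize}
A point in a zone, or in a slow-down square, arrives by a box step and leaves by one. So clusters begin and end outside these sets.

\subsection{Strings of box steps}

\begin{lemma}\label{l:box}
Let $\epsilon$ and $\delta_0$ be small. Suppose a string of box steps begins outside the zones and slow-down squares, with a vector of slope at most $\frac12$. Then the images $v$ of this vector stay uniformly inside the cones. The derivative $B$ of any substring satisfies
\begin{equation}\label{e:maximal}
|Bv|\ge c\|B\|\,|v|\ge c|v|,
\end{equation}
and $|v|$ grows exponentially during repeated exchange steps.
\end{lemma}

\begin{proof}
For the model maps $\mathsf T$, $\Psi_0$ and the exchange we have (K1) and (K2). We must check that they survive the $O(\epsilon+\delta_0)$ errors in the stages.

A step that is not weak leaves the vector at a definite angle from the boundary of the cone. A weak step that is not isometric has bounded derivative and acts at a definite relative distance from the singular points. It therefore reduces this angle by at most a bounded factor, up to an error $O(\epsilon+\delta_0)$. A run of weak steps contains boundedly many such steps.

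The remaining steps of the run form boundedly many sequences near one singular point. There a stage at level $\delta$ fixes the singular point in our charts. By Lemma~\ref{l:henon}(a), its derivative in true units is $I+O(\epsilon d+\delta)$, where $d$ is the distance to that point in the chart. Both $d$ and $\delta$ vary geometrically, so these errors sum to $O(\epsilon+\delta_0)$. The vector, and the direction from the singular point, each turn by at most this amount. The cone field near the singular point depends only on that direction. So the vector stays uniformly inside the cone.

An area-preserving linear map that preserves $\mathcal C$ does not decrease $dx^2-dy^2$ on $\mathcal C$. If it maps $\mathcal C$ uniformly into its interior, it increases this form by a definite factor~\cite{Wo}. The gain from one such step exceeds the errors in the adjacent weak run. Hence $|Bv|\ge c|v|$. Weak runs inside the exchange box have bounded length, because the exchange removes the resident singularity. This gives the exponential growth.

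Finally, run the same argument backwards from a vector in the middle of the complementary cone. This gives a second vector that is uniformly transverse to $v$ at every step. Since $\det B=1$, we obtain $\|B\|\le C|Bv|/|v|$.
\end{proof}

\subsection{Unstable vectors}
Call a vector \emph{unstable} if it is a forward image of a horizontal vector based at the end of a separator. Define \emph{stable} vectors by time reversal.

\begin{proposition}\label{p:hyp}
Let $n_0$ be large.
\begin{enumerate}
\item A cluster contains at most $C$ passages that do not belong to a stage begun in a box. At most $C$ times in a cluster, the orbit moves from within $\frac32$ times a box to outside twice the next box.
\item Lemma~\ref{l:box} applies to unstable vectors on each maximal string of box steps.
\item Away from steps begun in a box, unstable vectors have slope at most $C$ at the start of every gap and every passage core. The only exceptions are passages inside a run of type (B) with $|\xi|\le R_i-1$, and the gaps of at most two steps that precede them.
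\end{enumerate}
Consequently a gap of $m$ steps stretches an unstable vector by at least $c\lambda^m$, and the core of a passage in (3) stretches it by at least $c|V|$. The mirror statements hold for stable vectors.
\end{proposition}

\begin{proof}
Part (1) follows from Lemma~\ref{l:runs}(3) and the list of cluster types. For the transit and exchange boxes, note that outside them the map is linear, and in the chart of the box each coordinate is monotone in modulus.

A separator turns slope at most $C$ into slope $O(\lambda^{-n_0})$. So it suffices to prove (2) and (3) for one cluster, entered with slope at most $1/100$, and to show that the vector leaves it with slope at most $C$. We write directions as $(r,-1)$ in the components of~\eqref{e:matrix}.

\emph{Type (A).} After the first passage, \eqref{e:mild} gives $|r|\ge1.18$. Between the two passages the derivative is $\pm g_m$, where $m=(1+O(w))|\mu\nu|\ge1-O(w)$ by~\eqref{e:cross}. After the second passage, therefore, $|r|\ge1.2-0.86>\frac14$.

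\emph{Type (B), outgoing.} If the run starts at link $N$, that passage produces slope $O(1/\lambda)$. A stage begun in $3P$ is covered by Lemma~\ref{l:box}. A stage begun outside $P$ ends outside the zone. By Lemma~\ref{l:runs}(2) and~\eqref{e:angle}, its derivatives are those in Lemma~\ref{l:henon}(b), up to errors $o(1)$. So the slope stays below $3$, and is below $\frac14$ if the stage is completed.

\emph{Type (B), incoming.} Apply the previous case to $f^{-1}$ and pass to complementary cones. An incomplete stage, which can occur only at the start, takes slopes below $\frac13$ to slopes below $\frac12$. A complete stage outside the boxes takes slopes below $4$ to slopes below $\frac12$. Only the first two passages of a stage can have $|\xi|>R_i-1$. The vector has bounded slope before the first of them, and $|r|\ge1$ before the second. The run may end with one further passage, which has $|V|\ge\lambda-3$ and is harmless.

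\emph{Type (C).} An incoming part of type (A) ends with a passage having $|V|\ge\lambda-1$. It therefore delivers slope below $\frac12$, outside the zone. An incoming part of type (B) was treated above. Lemma~\ref{l:box} and the linear steps then carry the vector to the outgoing device. There it either starts a run of type (B) inside the cone, or it lies outside the zone with slope at most $1$. In the latter case link $1$ has $|V|\ge\lambda-1$, and the computation for type (A) applies.

The stretching bounds follow from (3) and~\eqref{e:matrix}, since in the exceptional cases the matrices involved are bounded.
\end{proof}

Everything in this section also holds with $2n_0$ in place of $n_0$.

\section{Growth of unstable curves}\label{s:growth}

\subsection{Regular curves}
A curve $\gamma\colon[0,1]\to X$ is \emph{regular} if its tangent vectors are unstable and its \emph{nonlinearity} $\sup|\gamma''|/\inf|\gamma'|$ is at most a small constant $c_1$. Its \emph{speed} is $|\gamma|=\sup|\gamma'|$. We use flat coordinates, except inside exchange boxes, where we use a rescaled smooth chart. Curves enter and leave these boxes at a definite relative distance from the vertex, so the change of chart is harmless.

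To \emph{cut} $\gamma$ is to split $[0,1]$ into intervals of lengths $p_j$, select one with probability $p_j$, and reparametrize it affinely. On average this preserves the measure $\gamma_*d\tau$. It multiplies speed and nonlinearity by about $p_j$. In particular, cutting into $C$ equal parts makes the nonlinearity as small as we like.

If $\gamma_{k+1}=\Phi_k\gamma_k$, and $B_{k,n}$ is the derivative from time $k$ to time $n$, then
\begin{equation}\label{e:second}
\gamma_n''=B_{0,n}\gamma_0''+\sum_{k<n}B_{k+1,n}\,D^2\Phi_k(\gamma_k',\gamma_k').
\end{equation}
By Proposition~\ref{p:hyp}, a gap increases the nonlinearity by at most a factor $C$.

\begin{lemma}\label{l:passage}
Suppose a curve is regular at the start of a gap and then lies in a link disk, on a passage that is not part of a stage begun in a box. It can be cut into pieces that are regular at the end of the core, in such a way that
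\[
\sum_jp_j^{1/2}\,\underline V_j^{-1/4}\le C,
\]
where $\underline V_j=\inf|V|$ on the $j$-th piece.
\end{lemma}

\begin{proof}
First cut into $C$ equal parts, so that the nonlinearity is some small $c_2$. If the slope at the start of the gap is large, all points are in the exceptional case of Proposition~\ref{p:hyp}(3). The curve then lies in a bounded part of a chart~\eqref{e:chart}, where the return map is bounded in $C^2$. A further cut into $C$ parts suffices.

Otherwise, in the disk we have
\[
|h'|\le C\delta^2|x'|,\qquad|h''|\le Cc_2\delta^2|x'|,\qquad|x''|\le Cc_2|x'|.
\]
Outside the strip the transition has first and second derivatives at most $C'$ and $C'/\delta_0$, and $|\partial_xs|\ge1/C'$. Cutting into $C'$ parts is enough there. These contribute $o(1)$ to the sum, since $|V|\ge1/(C'\delta_0^2)$.

In the strip $|x'|\le C\rho$, and the third derivatives of $G$ other than $G_{xxx}$ are at most $C'/\delta_0$. Differentiating~\eqref{e:gen} twice gives $|s'|\le C\vartheta|x'|$ and
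\[
\frac{|s''|}{\vartheta|x'|}+\frac{|y''|}{|x'|}\le Cc_2+C|x'|\,|\partial_x\log\vartheta|+o(1).
\]
At the end of the core the tangent has length at least $c\vartheta|x'|/\delta$, so the right side bounds the nonlinearity. The same identities apply to mirror links, with the roles of the two sides reversed. It is therefore enough to partition the range of $x$ into intervals $I$ with $|I|\sup_I|\partial_x\log\vartheta|\le C$, and then cut each into $C$ parts.

Put $\tau=|\xi|-R_i$. The regions $\tau\le0$ and $\tau\ge\frac14$ need boundedly many intervals. For $0<\tau<\frac14$, formula~\eqref{e:angle} reads $\vartheta=A+A'e^{-1/\tau}$. The variation of $s$ along the curve changes $\vartheta$ only by a factor $1+o(1)$, so we may freeze $A$ and $A'$ at the innermost point. Let $\tau_*$ be the point where the two terms are equal, or $\frac14$ if there is none.

On $(0,\tau_*)$, convexity gives $\partial_\tau\vartheta\le A/(\tau_*-\tau)$, and we cut at the points $\tau_*(1-2^{-j})$. These lengths are geometric, so their contribution to $\sum p_j^{1/2}$ is bounded.

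On $(\tau_*,\frac14)$ we cut at the points $1/j$. The values of $\vartheta$ on these intervals are comparable to a geometric progression. By~\eqref{e:hs} we have $\delta\le C\sqrt{\vartheta_{\min}}+C\rho\vartheta$, where $\vartheta_{\min}$ is the least value on the curve. Hence
\[
|V|\ge c\min\bigl(\vartheta/\vartheta_{\min},\ \rho^{-2}\vartheta^{-1}\bigr),
\]
and $\sum\underline V_j^{-1/4}\le C$ over these intervals.
\end{proof}

\begin{lemma}\label{l:move}
Let $\gamma$ have nonlinearity at most $Cc_1$, have unstable tangents, and lie in $\frac32$ times a box. We can cut it repeatedly and apply box steps, until the selected piece $\tilde\gamma$ misses twice the next box, in such a way that $\tilde\gamma$ is regular and
\[
\E\bigl(|\gamma|/|\tilde\gamma|\bigr)^{\varsigma}\le C
\]
for some $\varsigma>0$. Moreover, the points that stay in a tripled exchange box for $L$ steps have area at most $Ce^{-cL}$.
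\end{lemma}

\begin{proof}
Cut into $C$ equal parts. Before each step, bisect until the speed is at most $c_3b$, with $c_3$ small. Here $b$ is the size of the first box as long as the boxes are incoming, and the size of the current box afterwards.

Fix a selected piece. Let $\ell_k$ be the speed of its preimage at step $k$, and let $b_k$ be the size of that box. By~\eqref{e:second} and~\eqref{e:maximal}, its nonlinearity is at most $C$ times the sum of its initial nonlinearity and $\sum\ell_k/b_k$. The last sum is at most $Cc_3$, for the following reasons.
\begin{itemize}
\item In the incoming boxes, $\ell_k\le c_3b_0$ and $b_k$ grows geometrically.
\item In the exchange box, $\ell_k$ decays geometrically backwards in time.
\item In the outgoing boxes, $\ell_k\le C\ell_n$ for $k\le n$, and $b_k$ grows geometrically backwards in time.
\end{itemize}
Induction on the steps shows that all pieces are regular.

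A curve tangent to $\mathcal C$ meets each vertical leaf of $D_1$ or $\Sigma^\pm$ at most twice. So an unstable curve inside a fixed multiple of a box of size $b$ has length at most $Cb$. Consider a piece of speed at least $cb$, in an exchange box or an outgoing box. By Lemma~\ref{l:box}, its length relative to the box grows geometrically. Within $C$ steps some point of it has therefore left the tripled box. Derivatives over $C$ steps are bounded, so a definite fraction of the piece has stopped by then.

In particular the procedure ends almost surely, and the number $Y$ of steps after the first bisection in an outgoing box has a geometric tail. Up to that bisection the speed is at least $c|\gamma|$, and afterwards it stays comparable to the box size. So $|\tilde\gamma|\ge c\lambda^{-Y}|\gamma|$, which gives the moment bound.

For the last claim, points very near a singular point leave the exchange box within two steps. Foliate the rest by short horizontal arcs of $\Sigma^-$, and use the same escape argument.
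\end{proof}

\subsection{The growth process}
Call the link disks and the boxes \emph{obstacles}. Starting from a regular curve, apply the following rules at each time.
\begin{enumerate}
\item If the speed exceeds $\ell_0$, call the time \emph{successful} and bisect until it does not.
\item Cut at the first and last point of the curve in each obstacle it meets.
\item If the selected piece lies between two such points, apply Lemma~\ref{l:passage} or Lemma~\ref{l:move} to it. Otherwise apply $f$, which equals $F$ on the piece.
\end{enumerate}

Take $\ell_0$ small compared with the distances between the link, entry and exit points, $o$, and the other points of their orbits. A curve of length $\ell_0$ then meets either one obstacle, or boxes lying along at most sixteen geometric sequences. So in rule~(2) we have $\sum p_j^{1/2}\le C_0$, with $C_0$ absolute, and we may assume $\lambda\ge C_0^4$. Inside the core of a passage, a cut of type (2) can occur only at the link disk and at the two ends of the core.

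Call a point \emph{$L$-good} if, for times $|n|\le L^{60}$, its orbit has no passage of depth below $e^{-L}$ and does not stay in a tripled exchange box for $L$ steps. By Lemma~\ref{l:move}, the other points have area at most $e^{-cL}$ for large $L$. The levels in a run are monotone, so along a good orbit clusters and cores last at most $CL^2$ steps.

\begin{lemma}\label{l:growth}
Fix $A$. For large $L$, let $0\le\phi\le1$ have Lipschitz constant at most $e^{AL^2}$. There is a measure on realizations of the process, of mass at most $1$, with the following properties.
\begin{enumerate}
\item For $CL^2\le n\le L^{50}$, the superposition of the curves at time $n$ has density at most $U^n\phi$. The deficit in $L^1$ is at most $e^{-cL}$.
\item Outside a set of realizations of measure $e^{-cL}$, the following holds for times between $C_AL^4$ and $L^{50}$. Every interval of length $C_AL^4$ contains a successful time. Moreover, with $K=e^{CL^2}$, the curves satisfy $|\gamma'|\ge1/K$ and $|\gamma''|\le K$.
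\end{enumerate}
The constants $c$ and $C$ do not depend on $A$.
\end{lemma}

\begin{proof}
Divide the torus into squares of side $r=e^{-A'L^2}$, with $A'$ large, and discard those that contain no good point. Within $CL^2$ steps a good point completes a separator for the threshold $2n_0$. This is a separator for the threshold $n_0$ for every point of its square. Fill the image of the square at that time with horizontal segments of length $r^2$, up to a negligible remainder. Give them the constant density $\min\phi$, the minimum being over the square. Running the process from these segments proves (1).

To each random operation assign a loss $\mathcal X$:
\begin{itemize}
\item $\log(1/p_j)$ for a cut of type (2);
\item $\log(1/p_j)-\frac12\log\underline V_j$ for Lemma~\ref{l:passage};
\item $\log(|\gamma|/|\tilde\gamma|)$ for Lemma~\ref{l:move}.
\end{itemize}
We may assume $\varsigma\le\frac12$. By those lemmas and Jensen's inequality, conditionally on the past, $\E e^{\varsigma\mathcal X}\le e^{\varsigma\bar{\mathcal X}}$. Here $\bar{\mathcal X}=\frac12\log\lambda$ in the first case and $\bar{\mathcal X}=C$ in the other two. By Doob's inequality and a union bound, outside a set of measure $e^{-cL}$ we have $\sum(\mathcal X-\bar{\mathcal X})\le L$ over every range of operations.

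We may regard the pieces as selected by a uniformly distributed point of the initial segment. The law of this point is dominated by area, so we may also assume that it is good.

Consider a time interval without a success, and use Proposition~\ref{p:hyp}. Apart from the total fluctuation $L$, the logarithm of the speed changes as follows.
\begin{itemize}
\item It gains at least $\frac12\log\lambda$ in each step of a gap.
\item It gains at least $\frac12\log|V|$ in each passage.
\item It loses at most $C$ for each gap, passage, or use of Lemma~\ref{l:move}.
\end{itemize}
By Proposition~\ref{p:hyp}(1), the last losses add up to at most a constant $C_1$ per cluster or steep passage, and $C_1$ does not depend on $n_0$. We fix $n_0$ so that $\frac18n_0\log\lambda\ge2C_1$. Then each separator pays for these losses and leaves a net gain of at least $1$.

A good orbit completes a separator in every $CL^2$ steps. The incomplete clusters at the two ends cost at most $CL^2$. So over $m$ steps without a success, the logarithm of the speed increases by at least
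\[
cm/L^2-CL^2 .
\]
The initial speed is $r^2$, and after a success it is at least $\ell_0/2$. This gives the successful times and the lower bound on $|\gamma'|$. Every time is within $CL^2$ steps after one at which the nonlinearity is bounded, and $f$ is $C^2$. This gives the bound on $\gamma''$.
\end{proof}

The same lemma holds for $f^{-1}$, with stable curves.

\section{Overlap and stability (Lemmas~\ref{l:minor} and~\ref{l:stable})}\label{s:lemmas}

\begin{proof}[Proof of Lemma~\ref{l:minor}]
A curve leaving an obstacle has length $o(1)$, and it then grows only by linear steps. So at a successful time it is $o(1)$-close to a horizontal segment of length at least $\ell_0/2$, and its speed is bounded.

By minimality there is $k_0$, depending only on $F$ and $\ell_0$, with the following property. For $k=k_0$ and $k=k_0+1$, the image under $F^k$ of any such segment crosses any vertical segment of length $\ell_0/2$, at a definite distance from the endpoints and vertices. Since $f$ is $o(1)$-close to $F$, the image under $f^k$ of a successful unstable curve meets every successful stable curve.

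Apply Lemma~\ref{l:growth} to $j_z/\|j_z\|_\infty$, with $L=C|\log\varepsilon|$ so large that $e^{-cL}\ll\varepsilon^2$. At least half of the mass has a success in $[T,2T]$. So for some $m\in[T,2T]$, the function $U^mj_z$ dominates a superposition of successful curves of mass $c/T$. In the same way, for some $m'\in[T,2T]$, the function $U^{-m'}j_{z'}$ dominates a superposition of successful stable curves of mass $c/T$.

Let $\gamma$ and $\tilde\gamma$ be intersecting curves of bounded speed. Mollify their measures at a small scale $r$. Both mollifications are at least $c/r$ on a common disk of radius $cr$, so the integral of their product is at least $c$. Integrate over pairs of curves and let $r\to0$. This gives
\[
\langle U^{m+k}j_z,U^{-m'}j_{z'}\rangle\ge cT^{-2}\qquad(k=k_0,\ k_0+1),
\]
and we take $n=m+m'+k_0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:stable}]
By splitting into positive and negative parts, assume $0\le\phi,\psi\le1$. It suffices to show that
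\[
I(a)=\int U^m\phi(z)\,U^{-n}\psi(z+a)\,dz
\]
varies by at most $e^{-cL}$ for $|a|\le2\varepsilon$. Below, $K=e^{CL^2}$, with $C$ independent of $A$.

We first claim that an unstable vector at a good point, and a stable vector at any point within $1/K$ of it, make an angle of at least $1/K$. Here both vectors are assumed to have started at least $L^4$ steps away. Move forward at most $CL^2$ steps, to the end of a separator of the good point for the threshold $2n_0$. This is also a separator for the other point. By Proposition~\ref{p:hyp} and its mirror image, the unstable vector now has slope $O(\lambda^{-n_0})$, while the stable vector has slope at least $c$. Pulling back proves the claim.

Apply Lemma~\ref{l:growth} forwards to $\phi$ and backwards to $\psi$, and discard the exceptional realizations. Cut the remaining curves into pieces with speed between $K^{-C}$ and $K^{-2}$, along which the direction varies by at most $K^{-2}$. Keep only the pieces that contain a good point. On each piece, multiply the parameter measure by a weight $0\le\varpi\le1$ that vanishes at the ends, has Lipschitz constant $e^L$, and equals $1$ except on a set of length $2e^{-L}$.

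We have only removed mass, at most $e^{-cL}$ in total. Both densities are bounded by $1$, so $I(a)$ changes by at most $e^{-cL}$, uniformly in $a$. By the change of variables formula, the new $I(a)$ is an integral, over pairs of pieces of total mass at most $1$, of
\[
\sum_{\gamma(\tau)+a=\tilde\gamma(\tilde\tau)}\frac{\varpi(\tau)\,\varpi(\tilde\tau)}{|\det(\gamma'(\tau),\tilde\gamma'(\tilde\tau))|}.
\]
By the claim this sum has at most one term, and its denominator is at least $K^{-C}$. The implicit function theorem shows that it is Lipschitz in $a$ with constant $K^C$. Choose $A$ so large that $K^C\varepsilon\le e^{-L}$. This completes the proof.
\end{proof}

\end{document}
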